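\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\tilde X}
\newcommand{\tM}{\tilde M}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1:}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Stability of Tori and Aspherical Manifolds under Lower Ricci Curvature}
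\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M_i^n,g_i)\xrightarrow{GH}(X,\dist_X)$ be closed aspherical manifolds with $\Ric_{g_i}\ge-(n-1)$ and $\diam(M_i)\le D$, and let $k$ be the rectifiable dimension of $X$. We prove that every tangent cone of $X$ is a $k$-dimensional metric cone, that $X$ has Hausdorff and topological dimension $k$, and that $n-k$ is the rank of a virtually nilpotent normal subgroup of $\pi_1(M_i)$. If $k\le3$, then $X$ is a discrete quotient of a contractible manifold. In particular, a limit of $n$-tori is homeomorphic to $T^k$ whenever $k\le 3$, for every $n$. Together with Zhou's counterexamples for $k\ge4$, this settles a question of Petrunin and of Bru\`e, Naber and Semola for all $n$ and $k$.
\end{abstract}

\maketitle

\section{Introduction}

What survives of a manifold in a collapsed limit depends on the curvature bound in force. For bounded sectional curvature the answer is the theory of Cheeger, Fukaya and Gromov \cite{CFG}. It is especially clean for aspherical manifolds of bounded diameter. By a theorem of Fukaya \cite{Fukaya}, the limit is then a discrete quotient of a contractible manifold, and the lost dimensions are carried by a nilpotent normal subgroup of the fundamental group.

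We consider sequences of closed manifolds $(M_i^n,g_i)$ that satisfy only
\begin{equation}\label{H}
\Ric_{g_i}\ge-(n-1)\,,\qquad \diam(M_i)\le D\,.
\end{equation}
A Gromov--Hausdorff limit $X$ has a \emph{rectifiable dimension} $k\le n$: its tangent cones are $\R^k$ almost everywhere \cite{CN}. If $k=n$, then all tangent cones are metric cones and $X$ is a manifold away from a set of codimension two \cite{CC1}. If $k<n$, this picture breaks down. Tangent cones need not be metric cones \cite{CC1}, and the Hausdorff dimension may exceed $k$ \cite{PanWei}. Manifold regularity persists for $k=2$ \cite{BD}, but from $k=3$ on there may be no manifold points at all \cite{HNW,Zhou2,Zhou3}.

Bru\`e, Naber and Semola \cite{BNS} proved that limits of tori with bounded diameter and a lower \emph{sectional} curvature bound are tori. They asked whether \eqref{H} suffices, as did Petrunin, and showed that it does for $n=3$. Zhou \cite{Zhou} then found counterexamples for all $n\ge k\ge4$. This left the range $k\le 3<n$. It was open already for collapsing $4$-tori, which Zhou could treat under a two-sided Ricci bound or a K\"ahler assumption. We close this gap.

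\begin{theorem}\label{thm:tori}
Let $(M_i^n,g_i)\xrightarrow{GH}(X,\dist_X)$ satisfy \eqref{H}, and assume that $X$ has rectifiable dimension $k\le3$. If the $M_i$ are homeomorphic to $T^n$, then $X$ is homeomorphic to $T^k$. If they are homeomorphic to nilmanifolds, then $X$ is homeomorphic to a $k$-dimensional nilmanifold.
\end{theorem}

The theorem comes from a structure theory that applies to all aspherical manifolds and to every $k$. Let $\Gamma_i=\pi_1(M_i)$ act on the universal cover $\tM_i$. After passing to a subsequence, there is an equivariant limit
\begin{equation}\label{eq:limit}
(\tM_i,p_i,\Gamma_i)\to(\tX,p,G)\,.
\end{equation}
Let $H$ be the identity component of the Lie group $G$, and let $\pi:\tX\to Y:=\tX/H$ be the projection. The discrete group $G/H$ acts properly on $Y$, with quotient $X$.

\begin{theorem}\label{thm:structure}
Let $(M_i^n,g_i)\xrightarrow{GH}(X,\dist_X)$ be closed aspherical manifolds satisfying \eqref{H}, and let $k$ be the rectifiable dimension of $X$. Then:
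\begin{enumerate}[(i)]
\item $H$ is a simply connected nilpotent group of dimension $n-k$. It acts freely, and $\tX$ is homeomorphic to $H\times Y$.
\item Every tangent cone $C$ of $Y$ is a metric cone, and $\R^{n-k}\times C$ is a tangent cone of $\tX$. Every tangent cone of $X$ is a metric cone of Hausdorff dimension $k$.
\item $Y$ is a topological $k$-manifold outside a closed set of Hausdorff dimension at most $k-2$. The space $X$ has a dense open subset which is a $k$-manifold, and its Hausdorff and topological dimensions equal $k$.
\item For large $i$ there is an exact sequence $1\to N_i\to\pi_1(M_i)\to G/H\to1$, with $N_i$ virtually nilpotent of Hirsch rank exactly $n-k$.
\item If $Y$ is a topological manifold, then it is contractible.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:three}
In the setting of Theorem \ref{thm:structure}, if $k\le3$ then $Y$ is a contractible topological $k$-manifold.
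\end{theorem}

Thus none of the pathologies of collapse listed above occurs for aspherical manifolds. For $k\le3$, which covers every collapsing sequence in dimension four, Fukaya's description of the limit holds under a lower Ricci bound. The restriction on $k$ is sharp. In Zhou's four-dimensional example, $Y$ is $\R^4$ with a lattice of projective planes crushed to points, and this is neither a manifold nor contractible.

Item (iv) sharpens Zamora's theorem \cite{Zamora} that collapse under \eqref{H} forces a nontrivial abelian normal subgroup. Rong \cite{Rong} extended \cite{BNS} to nilmanifolds, assuming either a lower sectional bound or \eqref{H} together with a Reifenberg condition on local covers. Under such a Reifenberg condition, Wang \cite{Wang2} constructs singular fibrations of $M_i$ over $X$. We make no regularity assumption on the covers.

\medskip

Let us indicate where the difficulties lie. As in \cite{BNS}, the starting point is that the universal covers do not collapse. There, Perelman's stability theorem makes $\tX$ a manifold, Newman's theorem excludes compact subgroups of $G$, and the Alexandrov slice theorem controls the quotient. None of this is available under \eqref{H}. We exclude tori in $H$ by a Urysohn width estimate on $\tM_i$. In place of the slice theorem, we show that a free action on a noncollapsed limit blows up to a group of translations. This uses a critical rescaling argument of the kind introduced by Pan \cite{Pan}.

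For $k=3$ we must then recognize $Y$ as a manifold. The recognition theorem of Bru\`e, Pigati and Semola \cite{BPS} concerns noncollapsed ${\rm RCD}(K,3)$ spaces, and $Y$ is not known to be one. We take from \cite{BPS} the exclusion of cones over $\mathbb{RP}^2$, the use of Baire's theorem to reach uniformly conical scales, and the idea of surrounding bad points by spheres. We obtain the spheres from the sphere theorem rather than from Green functions. Where the bad set contains a continuum, we use a Reifenberg theorem for quasi-metrics.

We do not prove that the finite stabilizers in Theorem \ref{thm:three} act locally linearly when $k=3$. We also leave open the following question, whose answer is positive for $n=4$ by \cite{Zhou}.

\begin{question}
Suppose that $n$-tori with $|\Ric_{g_i}|\le n-1$ and bounded diameter converge to a space of rectifiable dimension $4$. Is the limit homeomorphic to $T^4$?
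\end{question}

\section{Preliminary Results}

\subsection{Volume and Width of Aspherical Manifolds}

The Urysohn width $UW_{n-1}$ of a metric space is the infimum of the $w$ for which it admits a continuous map to an $(n-1)$-dimensional polyhedron with fibers of diameter at most $w$.

\begin{theorem}[{\cite[4.5.D and Appendix 1]{Gromov}}]\label{thm:gromov}
If $(M^n,g)$ is closed and aspherical, then $UW_{n-1}(\tM)=\infty$. If \eqref{H} holds as well, then all unit balls in $\tM$ have volume at least $v(n,D)>0$.
\end{theorem}

\begin{theorem}[\cite{LLNR,Papasoglu}]\label{thm:width}
There is $\eps_n>0$ with the following property. If every unit ball in a proper metric space can be covered by balls of radii $r_a$ with $\sum r_a^n<\eps_n$, then the space has $UW_{n-1}\le1$.
\end{theorem}

\subsection{Noncollapsed Ricci Limits}

Let $\mathcal M(n,v)$ be the class of pointed limits of complete $n$-manifolds with $\Ric\ge-(n-1)$ whose unit balls have volume at least $v$. By Theorem \ref{thm:gromov}, for some $v>0$ it contains $\tX$, the magnifications $r^{-1}\tX$ with $r\le1$, and their limits.

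Let $\theta(x,r)$ be the ratio of $\mathcal H^n(B_r(x))$ to the volume of an $r$-ball in hyperbolic space. It is continuous in $x$ and nonincreasing in $r$. Hence the density $\theta(x)=\lim_{r\to0}\theta(x,r)\le1$ is lower semicontinuous. We use freely the following results of Cheeger and Colding \cite{CC0,CC1,CC2}: volume convergence, the splitting theorem, and the theorem that volume cones are metric cones. We also use that the singular set $\{\theta<1\}$ has Hausdorff dimension at most $n-2$, and that a closed subset of it has connected dense complement.

\begin{theorem}\label{thm:facts}
Let $Z\in\mathcal M(n,v)$.
\begin{enumerate}[(a)]
\item {\rm\cite[Theorem 0.8]{PanRong}} There is $\eta(n,v)\in(0,1)$ such that, for every $x\in Z$, each nontrivial group of isometries moves some point of $\bar B_1(x)$ by more than $\eta$.
\item {\rm\cite{Anderson}} There are $\eps(n,v)>0$ and $N(n,v)$ such that, if $Z$ is a Riemannian manifold and $r\le1$, the image of $\pi_1(B_{\eps r}(x))$ in $\pi_1(B_r(x))$ has at most $N$ elements.
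\item {\rm\cite{Honda,BBP}} If $Z$ is a limit of orientable manifolds, then every open subset of $Z$ which is a topological manifold is orientable.
\item {\rm\cite[Theorem 1.6]{BPS}} If $Z=\R^{n-3}\times C$ with $C$ a metric cone, then the cross-section of $C$ is homeomorphic to $S^2$.
\end{enumerate}
\end{theorem}

A metric cone with two distinct vertices splits off the line through them. So the cones that we meet have the form $\R^m\times C'$, where $C'$ has no lines and a unique vertex. Each isometry of such a cone is an isometry fixing a given vertex $o$, which commutes with the dilations at $o$, followed by a translation of $\R^m$.

\subsection{Limits of Deck Groups}

Let $f_i$ denote the approximations from large balls of $\tM_i$ to $\tX$ in \eqref{eq:limit}.

\begin{theorem}\label{thm:groups}
Assume \eqref{H} and \eqref{eq:limit}, and let $k$ be the rectifiable dimension of $X$.
\begin{enumerate}[(a)]
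\item {\rm\cite{Wang}} $H$ is nilpotent and $Y$ is simply connected.
\item {\rm\cite[Theorem 3.10]{FY}, \cite{Wang}} For large $i$ there are epimorphisms $\Phi_i:\Gamma_i\to G/H$ such that $\Phi_i(\gamma_i)=gH$ eventually whenever $\gamma_i\to g$. Given $\eps>0$, for large $i$ the kernel $N_i$ is generated by elements moving $p_i$ by less than $\eps$.
\item {\rm\cite{KW}, \cite[Theorem 2.27]{NZ}} For small $\eps$ and large $i$, the subgroup generated by the elements moving $p_i$ by less than $\eps$ is virtually nilpotent of rank at most $n-k$. Hence so is $N_i$.
\end{enumerate}
\end{theorem}

Choose in $\bar B_D(p_i)$ a representative $a$ of each $\Gamma_i$-orbit, and put $F_i(\gamma a)=\Phi_i(\gamma)\pi(f_i(a))$. The maps $F_i:\tM_i\to Y$ are equivariant, possibly discontinuous, and converge to $\pi$ on bounded sets. By equivariance there are $\eps_i\to0$ such that, on all of $\tM_i$,
\begin{equation}\label{eq:F}
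\dist(F_i(a),F_i(b))\le \dist(a,b)+\eps_i\qquad\text{if }\dist(a,b)\le1\,.
\end{equation}

\subsection{Three-Manifolds}

Three-manifolds carry their PL structure, and embedded spheres are PL. Besides the Poincar\'e conjecture \cite{Perelman}, we need the sphere theorem and a theorem of Epstein.

\begin{theorem}[{\cite[Theorems 4.3 and 9.8]{Hempel}}]\label{thm:3mfd}
Let $V$ be a connected orientable $3$-manifold.
\begin{enumerate}[(a)]
\item If $N$ is a proper $\pi_1$-invariant subgroup of $\pi_2(V)$, then some embedded sphere has its class outside $N$.
\item If $V$ is compact and $\pi_1(V)$ has torsion, then $V$ has a closed connected summand with nontrivial finite fundamental group.
\end{enumerate}
\end{theorem}

\subsection{A Reifenberg Theorem for Quasi-Metrics}

The Reifenberg theorem of Cheeger and Colding (\cite[Theorem A.1.1]{CC1}, see also \cite{KM}) concerns a complete metric space in which every ball of radius $r\le R$ centered in $B_R(y)$ is $\eps r$-close to a Euclidean $m$-ball. For $\eps\le\eps(m)$, it gives a chart around $y$, which is itself a Gromov--Hausdorff approximation. We need a version without the triangle inequality.

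A symmetric function $q\ge0$ on $Y\times Y$ is \emph{$\delta$-flat at $(w,r)$} if there is a map $h:\{a: q(w,a)<r\}\to\R^m$ with $h(w)=0$, whose image is $\delta r$-dense in $B_r(0)$, such that $\big||h(a)-h(b)|-q(a,b)\big|\le\delta r$ for all $a,b$.

\begin{proposition}\label{prop:reif}
There is $\delta(m)>0$ with the following property. Let $(Y,\dist)$ be a proper metric space, and let $q$ be symmetric with $\dist\le q\le L\dist$. If $q$ is $\delta(m)$-flat at $(w,r)$ for all $w\in B_R(y)$ and $r\le R$, then $y$ has a neighborhood homeomorphic to $\R^m$.
\end{proposition}

\begin{proof}
We use a nearly sharp form of Frink's chain construction \cite{Frink}. Let $O=\bar B_{R/10L}(y)$, and write $\delta=\delta(m)$. For $a,b,c\in O$, flatness at $b$ with $r=2\max\{q(a,b),q(b,c)\}$ gives
\begin{equation}\label{eq:tri}
q(a,c)\le(1+6\delta)\big(q(a,b)+q(b,c)\big)\,.
\end{equation}
Fix a small $\kappa>0$ and put $\alpha=1-\kappa$. The weight of a chain $a_0,\dots,a_l$ in $O$, with consecutive points distinct, is $W=\sum q(a_{i-1},a_i)^\alpha$. We prove by induction on $l$ that $q(a_0,a_l)^\alpha\le(1+\kappa)W$.

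Let $N\ge2$. Starting from $a_0$, take alternately a maximal, possibly empty, subchain of weight at most $W/N$ and the edge that follows it. This cuts the chain into at most $N$ edges and $N+1$ proper subchains. By \eqref{eq:tri} and the inductive hypothesis,
\[
q(a_0,a_l)\le(1+6\delta)^{2N}\big(1+(N+1)(2/N)^{1/\alpha}\big)W^{1/\alpha}\,.
\]
Since $1/\alpha>1$, we can choose $N$ and then $\delta$ so that the factor in front of $W^{1/\alpha}$ is at most $(1+\kappa)^{1/\alpha}$. This completes the induction.

The infimal weight $\dist'$ of a chain between two points is therefore a metric on $O$, with $(1+\kappa)^{-1}q^\alpha\le\dist'\le q^\alpha$. It induces the original topology. As $\kappa\to0$, we have $u^\alpha\to u$ uniformly on bounded intervals. So for small $\kappa$ and $\delta$, the Reifenberg theorem applies to $(O,\dist')$ near $y$.
\end{proof}

\section{Proof of the structure theorem}

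The proof of Theorem \ref{thm:structure} has four steps.
\begin{itemize}
\item[(1)] We show that $H$ contains no torus, because its orbits would make $\tM_i$ thin in the sense of Urysohn.
\item[(2)] We show that the action of $H$ blows up to an action by translations.
\item[(3)] We deduce the statements on tangent cones, dimension and rank.
\item[(4)] We prove by a degree argument that $Y$ is contractible if it is a manifold.
\end{itemize}

\subsection{Step 1}

Let $T$ be the maximal torus of the connected nilpotent group $H$. It is characteristic in $H$, hence normal in $G$. Since $G$ is cocompact, the $T$-orbits have diameter at most some $D'$. Suppose that $T$ is nontrivial. Let $N(\delta)$ be the largest size of a $\delta$-separated family of $T$-orbits meeting $\bar B_{D+1}(p)$.

\claim{1.1} $N(\delta)\delta^n\to0$ as $\delta\to0$.

\smallskip
The fixed set of $T$ has measure zero. Indeed, at a density point $x$ of this set, $T$ would move $\bar B_r(x)$ by $o(r)$, against Theorem \ref{thm:facts}(a).

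The $\delta/2$-neighborhoods of the orbits in the family are disjoint and lie in a fixed ball $B$. Fix $s>0$. Orbits are connected, so the neighborhood of an orbit of diameter at least $s$ has volume at least $cs\delta^{n-1}$. Any other neighborhood has volume at least $c\delta^n$ and lies in $\{x:\diam(Tx)<s+\delta\}$. Hence
\[
c\,N(\delta)\delta^n\le(\delta/s)\,\mathcal H^n(B)+\mathcal H^n\{x\in B:\diam(Tx)<s+\delta\}\,.
\]
Let $\delta\to0$ and then $s\to0$. $\qed$

\medskip
Fix $\delta\in(0,1)$ with $N(\delta)(3\delta)^n<\eps_n$. Let $\eps_i\to0$ bound the errors of the $f_i$. Call $\{a,b\}\subset\tM_i$ a \emph{jump} if, for some ordering of the pair and some $\gamma\in\Gamma_i$,
\[
\gamma a\in\bar B_D(p_i)\,,\qquad \gamma b\in B_{D+D'+1}(p_i)\,,\qquad \dist\big(f_i(\gamma b),Tf_i(\gamma a)\big)\le\eps_i\,.
\]
Since $T$ is normal in $G$, jumps have two properties. If jumps $\{a_i,b_i\}$ converge to $\{a,b\}$, then $b\in Ta$. Conversely, if $a_i\to a$ and $b\in Ta$, then there are jumps $\{a_i,b_i\}$ with $b_i\to b$.

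Let $\dist_i'$ be the infimal cost of a chain, where a step costs its length but a jump may be made at cost $\delta$. This is a $\Gamma_i$-invariant metric on $\tM_i$. Jumps have bounded length, so $\dist_i'$ is bi-Lipschitz to the Riemannian distance.

\claim{1.2} For large $i$, every unit $\dist_i'$-ball is covered by $N(\delta)$ $\dist_i'$-balls of radius $3\delta$.

\smallskip
By invariance we may assume that the center lies in $\bar B_D(p_i)$. Choose $z^1,\dots,z^{N(\delta)}$ whose orbits form a maximal family as above, and choose $z_i^a\to z^a$. Let $w_i$ lie in the ball. It is reached from the center by a chain of cost at most $1+1/i$, which has at most $2/\delta$ jumps. So a subsequence of $w_i$ converges to some $w$, and $w\in T\bar B_{D+1}(p)$ by the first property of jumps. Then $\dist(w,Tz^a)\le\delta$ for some $a$. By the second property, $\dist_i'(w_i,z_i^a)\le2\delta+o(1)$. $\qed$

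\medskip
Theorem \ref{thm:width} now gives $UW_{n-1}(\tM_i)<\infty$, contradicting Theorem \ref{thm:gromov}. Hence $T$ is trivial, so $H$ is simply connected and has no nontrivial compact subgroup. Isotropy groups are compact, so $H$ acts freely. By \cite{Palais}, $\pi$ is a principal $H$-bundle, and it is trivial because $H$ is contractible.

\subsection{Step 2}

Let $\nu=\dim H$. Choose closed normal subgroups $\{e\}=H_0<\dots<H_\nu=H$ with $H_{l+1}/H_l\cong\R$, and put $W_l=\tX/H_l$. Then $H_{l+1}/H_l$ defines a free proper isometric flow $\phi^l_t$ on $W_l$, with quotient $W_{l+1}$. We write $x$ also for the images of $x\in\tX$ in these spaces. The function $\theta$ descends to all of them.

\begin{definition}
Let $x_j\in\tX$ and $r_j\to0$. The sequence $(x_j,r_j)$ is \emph{pinched} if $\theta(x_j)-\theta(x_j,\Lambda r_j)\to0$ for every $\Lambda>0$. It is \emph{straight} if for each $l$ there are $\tau_j>0$ such that
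\begin{equation}\label{S}
r_j^{-1}\dist\big(z_j,\phi^l_{\tau_jt_j}z_j\big)\to|t|
\end{equation}
whenever $z_j\in W_l$, $\dist(z_j,x_j)=O(r_j)$ and $t_j\to t\in[-\infty,\infty]$.
\end{definition}

If $(x_j,r_j)$ is pinched and $s_j=O(r_j)$, then every limit of $(s_j^{-1}\tX,x_j)$ is a metric cone with vertex at the base point.

Condition \eqref{S} says that for each $\eps>0$ and large $j$ the following holds on $B_{r_j/\eps}(x_j)$: the left side is within $\eps$ of $|t_j|$ when $|t_j|\le1/\eps$, and is at least $1/\eps-\eps$ otherwise. So straightness is preserved if we move $x_j$ by $O(r_j)$ or change $r_j$ by bounded factors. It is also preserved if we multiply $r_j$ by a sequence tending to $0$ slowly enough.

Suppose that $(x_j,r_j)$ is straight and $(r_j^{-1}W_l,x_j)\to C_l$ for all $l$. Then
\begin{equation}\label{eq:split}
C_l=\R\times C_{l+1}\,,\qquad\text{so that}\qquad C_0=\R^l\times C_l\,.
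\end{equation}
Indeed, by induction $C_0=\R^l\times C_l$, so the splitting theorem applies to $C_l$. The flows $\phi^l_{\tau_jt}$ subconverge to a flow moving every point by $|t|$. An orbit of this flow is a line, and the flow is the translation in the corresponding splitting. By \eqref{S} with $t=\pm\infty$, it is the whole limit group. So the quotients converge to the other factor.

\begin{proposition}\label{prop:straight}
\begin{enumerate}[(a)]
\item For every $x\in\tX$ and $r_j\to0$, the sequence $(x,r_j)$ is straight.
\item If $(x_j,R_j)$ is pinched and straight, and $0<r_j\le R_j$, then $(x_j,r_j)$ is straight.
\end{enumerate}
\end{proposition}

\begin{proof}
We assume both statements for the flows $\phi^0,\dots,\phi^{l-1}$ and prove them for $\phi=\phi^l$ on $W=W_l$. In case (a), put $x_j=x$ and call scales $s_j$ \emph{allowed} if $s_j\to0$. In case (b), call them allowed if $s_j=O(R_j)$. At allowed scales, \eqref{eq:split} shows that any limit $(C,o)$ of $(s_j^{-1}W,x_j)$ is a cone with vertex $o$, and that $\R^l\times C\in\mathcal M(n,v)$. Thus Theorem \ref{thm:facts}(a) holds on $C$. Define
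\begin{gather*}
\Delta(x,r,t)=r^{-1}\max_{z\in\bar B_r(x)}\dist(z,\phi_tz)\,,\qquad
\tau(x,r)=\min\{t>0:\Delta(x,r,t)=\eta\}\,,\\
\mu(x,r)=(\eta r)^{-1}\max_{0\le t\le\tau(x,r)}\dist(x,\phi_tx)\,.
\end{gather*}

\claim{2.1} At allowed scales, the flows $t\mapsto\phi_{t\tau(x_j,s_j)}$ subconverge to a nontrivial continuous isometric flow $\psi_t$ on $C$, locally uniformly in $t$.

\smallskip
Suppose that $t_j\to0$ and $\phi_{t_j\tau(x_j,s_j)}\to g$. Every power of $g$ moves $\bar B_1(o)$ by at most $\eta$, so $g$ is the identity. This gives equicontinuity. The limit is nontrivial because $\psi_1$ moves some point by $\eta$. $\qed$

\medskip
We call $\psi$ a \emph{limit flow}. Write $\psi_t$ as $\sigma_t$ followed by the translation by $a_t\in\R^m$, where $\sigma_t$ is a flow fixing $o$. We call $\psi$ a \emph{translation} if $\sigma$ is trivial. In that case $|a_t|=\eta|t|$. Consequently, if $\Lambda_j\to\Lambda\in(0,\infty)$, the limit flow at scales $\Lambda_js_j$ is also a translation, and
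\begin{equation}\label{eq:transl}
\tau(x_j,\Lambda_js_j)/\tau(x_j,s_j)\to\Lambda\,,\qquad\mu(x_j,\Lambda_js_j)\to1\,.
\end{equation}

\claim{2.2} If for each $\Lambda\ge2$ we have $\mu(x_j,\Lambda s_j)\ge1/2$ for large $j$, then $\psi$ is a translation.

\smallskip
Otherwise some $\sigma_{t_0}$ with $t_0>0$ moves a point of $\bar B_1(o)$ by more than $\eta$. It commutes with dilations. So for large $\Lambda$, the isometry $\psi_{t_0}$ moves a point of $\bar B_\Lambda(o)$ by more than $\eta\Lambda$. Then $\tau(x_j,\Lambda s_j)\le t_0\tau(x_j,s_j)$ for large $j$, and
\[
\limsup_j\mu(x_j,\Lambda s_j)\le(\eta\Lambda)^{-1}\max_{0\le t\le t_0}|a_t|\,.
\]
The right side is less than $1/2$ for large $\Lambda$, a contradiction. $\qed$

\claim{2.3} If all limit flows at some allowed scales $R_j$ are translations, then the same holds at any scales $s_j\le R_j$.

\smallskip
We first show that, for large $j$, we have $\mu(x_j,s)\ge1/2$ for all $s\le R_j$. If not, along a subsequence we can choose $s_j\le R_j$ with $\mu(x_j,s_j)<1/2$ and $\mu(x_j,s)\ge1/2$ for $2s_j\le s\le R_j$. By \eqref{eq:transl}, $s_j/R_j\to0$. Claim 2.2 then makes the limit flows at $s_j$ translations. So $\mu(x_j,s_j)\to1$, a contradiction.

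Now let $s_j\le R_j$ be arbitrary. If $s_j/R_j\to0$, use Claim 2.2. If this ratio has a positive limit, rescale. $\qed$

\claim{2.4} In case (a), some limit flow is a translation.

\smallskip
Suppose first that a limit flow $\psi$ moves $o$. Then $a_t$ is a nonconstant orbit of a one-parameter group of Euclidean motions, so $\dot a_0\neq0$. On $\lambda^{-1}C$, the flow $\psi_{\lambda t}$ converges to the translation by $t\dot a_0$ as $\lambda\to0$. A diagonal argument gives the claim.

Suppose now that all limit flows fix $o$. By the proof of Claim 2.1, there is $c\in(0,1)$ such that $\Delta(x,r,t)\le\eta/2$ whenever $r$ is small and $0\le t\le c\tau(x,r)$. Limit flows commute with dilations. So for any fixed $\Lambda>1$ and all small $r$, we have $\tau(x,r/\Lambda)\ge c\tau(x,r)$. Taking $\Lambda=2/c$ and iterating, we find that $r/\tau(x,r)\to0$ along a sequence $r\to0$. But the triangle inequality gives
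\[
\dist(x,\phi_1x)\le\big(1+1/\tau(x,r)\big)\eta r\,.
\]
Hence $\phi_1x=x$, which is impossible because the flow is free. $\qed$

\medskip
In case (b), the limit flows at $R_j$ are translations by assumption. In case (a), Claim 2.4 gives such scales, and by repeating terms we can make them tend to $0$ as slowly as we like. So by Claim 2.3, all limit flows at allowed scales are translations. This proves \eqref{S} for finite $t$, with $\tau_j=\tau(x_j,r_j)/\eta$.

It remains to show that $\dist(x_j,\phi_{u_j}x_j)/r_j\to\infty$ whenever $u_j/\tau(x_j,r_j)\to\infty$. We argue along subsequences. In case (b) we may assume that $R_j/r_j\to\infty$. If $u_j\ge\tau(x_j,R_j)$, the conclusion then follows from straightness at scale $R_j$. In case (a), if $u_j$ stays away from $0$, it follows from freeness and properness. If instead $u_j\to0$, we can choose $R_j\to0$ with $R_j\ge r_j$ and $\tau(x,R_j)>u_j$.

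So we may assume that $\tau(x_j,r_j)\le u_j<\tau(x_j,R_j)$. There is then $s_j\in[r_j,R_j]$ with
\[
\tau(x_j,s_j)\le u_j<\tau(x_j,\min\{2s_j,R_j\})\,.
\]
By \eqref{eq:transl}, the ratio $u_j/\tau(x_j,s_j)$ is bounded, and so $s_j/r_j\to\infty$. The limit flow at $s_j$ is a translation, so $\dist(x_j,\phi_{u_j}x_j)\ge(\eta-o(1))s_j$. This concludes the proof.
\end{proof}

\begin{corollary}\label{cor:moving}
If $x_j\to x$, $\theta(x_j)\to\theta(x)$ and $r_j\to0$, then $(x_j,r_j)$ is pinched and straight.
\end{corollary}

\begin{proof}
Let $R_j=r_j+\dist(x_j,x)$. By (a), $(x,R_j)$ is straight, and hence so is $(x_j,R_j)$. For fixed $\Lambda,s>0$ and large $j$ we have $\theta(x_j)\ge\theta(x_j,\Lambda R_j)\ge\theta(x_j,s)$, and $\theta(x_j,s)\to\theta(x,s)$. Letting $s\to0$ shows that $(x_j,R_j)$ is pinched. Now apply (b).
\end{proof}

\begin{corollary}\label{cor:regular}
Let $(x_j,R_j)$ be straight, with $(R_j^{-1}\tX,x_j)\to\R^n$. If $\dist(z_j,x_j)=O(R_j)$ and $r_j\le R_j$, then $(r_j^{-1}Y,z_j)\to\R^{n-\nu}$.
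\end{corollary}

\begin{proof}
We have $\theta(z_j,\Lambda R_j)\to1$ for all $\Lambda$. So $(z_j,R_j)$ is pinched and $(r_j^{-1}\tX,z_j)\to\R^n$. Apply (b) and \eqref{eq:split}.
\end{proof}

\subsection{Step 3}

By Proposition \ref{prop:straight}(a) and \eqref{eq:split}, every tangent cone $C$ of $Y$ is a metric cone, and $\R^\nu\times C$ is a tangent cone of $\tX$. Locally, $X$ is a quotient of $Y$ by a finite stabilizer. So its tangent cones are quotients of such cones by finite groups fixing the vertex, and they have Hausdorff dimension $n-\nu$. One of them is $\R^k$, so $k=n-\nu$. This proves (i) and (ii).

\claim{3.1} There is $\eps_0>0$ such that the open set $\{\theta>1-\eps_0\}\subset Y$ is a $k$-manifold.

\smallskip
Otherwise there are non-manifold points $y_j$ with $\theta(y_j)\to1$. By Proposition \ref{prop:straight}(a), we can choose $R_j$ so small that $(y_j,R_j)$ is straight and $\theta(y_j,jR_j)\to1$. By Corollary \ref{cor:regular}, the Reifenberg theorem applies on $B_{R_j}(y_j)$ for large $j$, a contradiction. $\qed$

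\medskip
We recall Federer's blow-up argument, in the form used in \cite{CC1}. If a closed set has positive $\mathcal H^s$-measure, then so does one of its blow-ups at a density point of the Hausdorff content. Applied to $Y$, this bounds the Hausdorff dimensions of $Y$ and $X$ by $k$.

Let $E\subset C$ be a blow-up of the closed set $\{\theta\le1-\eps_0\}$. By volume convergence, $\R^\nu\times E$ lies in the singular set of $\R^\nu\times C$. So $E$, and hence $\{\theta\le1-\eps_0\}$, has dimension at most $k-2$.

The regular points of $\tX$ are dense. Also, $Y\to X$ is a local homeomorphism on the dense open set where stabilizers are locally constant. Thus $X$ has a dense open subset which is a $k$-manifold. Topological dimension is at most Hausdorff dimension, so (iii) follows.

\claim{3.2} For large $i$, the rank $r$ of $N_i$ equals $n-k$.

\smallskip
By Theorem \ref{thm:groups}, we only need $n-r\le k$. Write $\Gamma=\Gamma_i$, $N=N_i$ and $\bar Q=G/H$. Both $\Gamma$ and $N$ are Poincar\'e duality groups, of dimensions $n$ and $r$. So $H^*(N;\Q\Gamma)$ is concentrated in degree $r$, where it is a free $\Q\bar Q$-module of rank one. By the Hochschild--Serre spectral sequence,
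\[
H^p(\bar Q;\Q\bar Q)=H^{p+r}(\Gamma;\Q\Gamma)\,,
\]
and this is nonzero exactly for $p=n-r$. Each $H^q(N;\Q\bar Q)$ is a finitely generated free $\Q\bar Q$-module. So the spectral sequence with coefficients $\Q\bar Q$ is concentrated in the column $p=n-r$. Hence the inflation map
\begin{equation}\label{eq:infl}
H^{n-r}(\bar Q;\Q\bar Q)\to H^{n-r}(\Gamma;\Q\bar Q)
\end{equation}
is injective and nonzero.

Since $\dim X=k$, the space $Y$ has a $\bar Q$-invariant cover by bounded open sets $U_a$, of multiplicity at most $k+1$ and with finitely many orbits. Its nerve $P$ has dimension at most $k$ and finite stabilizers. By \eqref{eq:F}, for large $i$ the interiors of the sets $F_i^{-1}(U_a)$ cover $\tM_i$. An invariant partition of unity then gives an equivariant continuous map $\tM_i\to P$. So \eqref{eq:infl} factors through the equivariant cohomology $H^{n-r}_{\bar Q}(P;\Q\bar Q)$, which vanishes if $n-r>k$. This proves the claim and (iv). $\qed$

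\subsection{Step 4}

Assume that $Y$ is a manifold. Then $\tX\cong H\times Y$ is a simply connected manifold and $\pi$ is a homotopy equivalence. By cocompactness, $Y$ is uniformly locally contractible. Using \eqref{eq:F} and induction over the skeleta of a fine triangulation, we can make $F_i$ continuous on all of $\tM_i$ by a perturbation of size $o(1)$. In the same way we make $f_i$ continuous on any fixed ball.

Let $z$ be a cycle of positive dimension in $\tX$, and let $U$ be a bounded connected open set containing it. For large $i$, the map $f_i:f_i^{-1}(U)\to U$ is proper. It has degree $\pm1$, because in Reifenberg charts around a regular point of $U$ it is close to an isometry between Euclidean balls. By Poincar\'e duality it is surjective on homology. So $z$ is homologous to $f_i(z_i)$ for some cycle $z_i$ in $f_i^{-1}(U)$.

On $f_i^{-1}(U)$, the maps $\pi\circ f_i$ and $F_i$ are uniformly close, hence homotopic. So $\pi(z)$ is homologous to $F_i(z_i)$. This cycle bounds, because $\tM_i$ is contractible and $F_i$ is globally defined. Thus $Y$ is acyclic. It is also simply connected, so it is contractible. This proves (v) and completes the proof of Theorem \ref{thm:structure}. $\qed$

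\section{Proof of the main result}

Assume first that $k=3$. Let $S\subset Y$ be the closed set of non-manifold points, let $\Omega=Y\setminus S$, and suppose that $S\neq\emptyset$. We proceed in four steps.
\begin{itemize}
\item[(1)] We choose a point $y\in S$ near which all blow-ups along $S$ are cones. We show that two-dimensional homotopies can be lifted from these cones to $\Omega$.
\item[(2)] If $S$ is totally disconnected near $y$, we surround its points by spheres and reach a contradiction.
\item[(3)] Otherwise we find a part of $S$ that looks like the axis of a cone at all scales. We open up the cone angle and contradict Proposition \ref{prop:reif}.
\item[(4)] We deduce Theorems \ref{thm:three} and \ref{thm:tori}.
\end{itemize}

\subsection{Step 1}

We have $\theta\le1-\eps_0$ on $S$, so $\pi^{-1}(S)$ lies in the singular set of $\tX$. Hence $\Omega$ is connected and dense. It is orientable by Theorem \ref{thm:facts}(c), applied to $H\times\Omega$. Since $Y$ is simply connected, every embedded sphere in $\Omega$ separates $Y$ into two components.

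\begin{lemma}\label{lem:torsion}
Every compact connected $3$-submanifold of $\Omega$ bounded by spheres is a punctured $3$-sphere. Every connected open subset of $\Omega$ has torsion-free fundamental group.
\end{lemma}

\begin{proof}
Let $P$ be such a submanifold, and cap off its boundary by balls to obtain $\hat P$. Crushing the components of $Y\setminus P$ beyond collars gives a map $Y\to\hat P$ which is surjective on $\pi_1$. So $\hat P$ is simply connected, and hence $\hat P\cong S^3$.

A torsion relation in an open subset already holds in a compact submanifold of it. So the second statement follows from the first and Theorem \ref{thm:3mfd}(b).
\end{proof}

\begin{lemma}\label{lem:loops}
Let $(x_j,r_j)$ be straight, and suppose that $B_j:=B_{r_j}(\pi(x_j))\subset\Omega$. If $c_j$ are loops within distance $o(r_j)$ of $\pi(x_j)$, then $c_j$ is null-homotopic in $B_j$ for large $j$.
\end{lemma}

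\begin{proof}
We first lift $c_j$ to a loop in $\tX$ within distance $o(r_j)$ of $x_j$. Let $s_j=o(r_j)$, and consider the principal $\R$-bundle $W_l\to W_{l+1}$. Each fiber over $B_{s_j}(x_j)\subset W_{l+1}$ is an affine line that meets $B_{s_j}(x_j)\subset W_l$. By \eqref{S}, two points of this intersection differ by a flow time $o(\tau_j)$. By \eqref{S} again, the convex hull of the intersection lies within $o(r_j)$ of $x_j$. A partition of unity gives a continuous section with values in these convex hulls. Composing such sections over all $l$, we obtain the lift.

Fix a large $j$ and approximate the lift by loops in $\tM_i$. By Theorem \ref{thm:facts}(b), their $N!$-th powers bound discs in balls of radius $r_j/2$ whose centers converge to $x_j$. Triangulate such a disc finely and send its vertices to $B_j$ by $\pi\circ f_i$. For large $i$, the local contractibility of the manifold $B_j$ lets us fill in the edges and faces. So $c_j^{N!}$ is null-homotopic in $B_j$. By Lemma \ref{lem:torsion}, so is $c_j$.
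\end{proof}

The restriction of $\theta$ to $S$ is lower semicontinuous. By Baire's theorem it has a point of continuity $y\in S$. Put $\beta=\theta(y)<1$. Call $(y_j,r_j)$ \emph{admissible} if $y_j\in S$, $y_j\to y$ and $r_j\to0$. By Corollary \ref{cor:moving}, admissible sequences are pinched and straight. After passing to a subsequence,
\[
(r_j^{-1}Y,y_j,S)\to(C,o,S_\infty)\,,
\]
where $C$ is a cone of density $\beta$. By Theorem \ref{thm:facts}(d) its cross-section is a $2$-sphere, so $C\cong\R^3$. Partitions of unity in these coordinates give continuous approximations $g_j:B_{20r_j}(y_j)\to C$.

Each point of $S_\infty$ is the base point of an admissible limit, so it is a vertex of $C$. Hence either $S_\infty=\{o\}$, or
\[
C=C_\beta:=\big(\R^3,\;dt^2+d\rho^2+\beta^2\rho^2d\omega^2\big)\quad\text{and}\quad S_\infty\subset A:=\{\rho=0\}\,.
\]
Here $(t,\rho,\omega)$ are cylindrical coordinates centered at $o$.

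\begin{lemma}\label{lem:transfer}
Let $K\subset B_{10}(o)\setminus S_\infty$ be compact, and let $u_j:P_j\to K$ be continuous maps from finite $2$-complexes. Let $v_j$ be continuous maps from subcomplexes of $P_j$ to $Y$, possibly empty, with $\sup\dist(g_jv_j,u_j)\to0$. Then for large $j$, the $v_j$ extend to maps $P_j\to\Omega$ with the same property.
\end{lemma}

\begin{proof}
Subdivide $P_j$ finely. Lift the new vertices approximately and join them by segments. The boundaries of the remaining triangles become loops of diameter $o(r_j)$, at distance at least $cr_j$ from $S$. Apply Lemma \ref{lem:loops} at scale $\kappa r_j$, for arbitrarily small $\kappa$. It shows that these loops bound discs of diameter $o(r_j)$ in $\Omega$.
\end{proof}

\subsection{Step 2}

Suppose that $S$ is totally disconnected in a closed ball around $y$. For $z\in S$, a \emph{$(z,r)$-loop} is a loop in $B_r(z)$ at distance at least $r/10$ from $S$. We say that $\mathcal P(z,r)$ holds if every $(z,r)$-loop is null-homotopic in $B_{10r}(z)\setminus S$. In the next three claims, $(y_j,r_j)$ is admissible with limit $(C,o,S_\infty)$.

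\claim{2.1} Unless $C=C_\beta$ and $S_\infty\supset A\cap\bar B_2(o)$, property $\mathcal P(y_j,r_j)$ holds for large $j$. In all cases, if $r_j'\in[r_j/2,r_j]$, then $\mathcal P(y_j,r_j')$ implies $\mathcal P(y_j,r_j)$ for large $j$.

\smallskip
The maps $g_j$ send $(y_j,r_j)$-loops into a fixed compact set $K\subset B_2(o)\setminus S_\infty$. Outside the excepted case, $B_3(o)\setminus S_\infty$ is a ball minus its center, or minus a proper closed subset of a diameter. So it is simply connected. Since $K$ lies in a compact polyhedron, all loops in $K$ contract in one compact subset of it. Lemma \ref{lem:transfer} lifts the contractions to $\Omega$.

In the excepted case, $K$ misses $A$. It can be deformed in $B_2(o)\setminus A$ into the circle $\{t=0,\rho=1/4\}$. By Lemma \ref{lem:transfer}, every $(y_j,r_j)$-loop is then homotopic in $B_{3r_j}(y_j)\setminus S$ to a $(y_j,r_j')$-loop. $\qed$

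\claim{2.2} There are $z_j\in S$ with $\dist(z_j,y_j)=o(r_j)$ such that, for each $\kappa>0$, property $\mathcal P(z_j,\kappa r_j)$ holds for large $j$.

\smallskip
By the second part of Claim 2.1, there is $r_0>0$ such that $\mathcal P(z,s)$ implies $\mathcal P(z,r)$ whenever $z\in S\cap B_{r_0}(y)$ and $s\le r\le r_0$. So it suffices to obtain $\mathcal P(z_j,s_j)$ for some $s_j=o(r_j)$.

If $y_j$ is the only point of $S$ in $B_{r_j/j}(y_j)$, take $z_j=y_j$ and $s_j=r_j/j^2$. Otherwise, choose a compact relatively open subset $S_j\ni y_j$ of $S$, contained in this ball and omitting some point of $S$ in it. Let $z_j\in S_j$ and $z_j'\in S\setminus S_j$ realize the distance $s_j\le r_j/j$ between the two sets. Every point of $S$ is at distance at least $s_j$ from $z_j$ or from $z_j'$. So in a limit along $(z_j,s_j)$, the midpoint of $z_j$ and $z_j'$ converges to a point of the axis outside the limit of $S$. In both cases the first part of Claim 2.1 applies. $\qed$

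\claim{2.3} For large $j$ there is an embedded sphere $\Sigma_j\subset\Omega$ such that the component of $Y\setminus\Sigma_j$ containing $y_j$ lies in $B_{3r_j}(y_j)$.

\smallskip
Let $Z\cong S^2$ be the unit sphere of $C$. It meets $S_\infty$ at most in the two points of the axis. Remove from $Z$ the open ball of radius $1/100$ around each $a\in Z\cap S_\infty$, and lift the rest to $\Omega$ by Lemma \ref{lem:transfer}. Apply Claim 2.2 to points of $S$ converging to $a$. It gives $z_j\to a$ satisfying $\mathcal P(z_j,r_j/50)$. The lifted boundary circle around $a$ is a $(z_j,r_j/50)$-loop, so it bounds a disc in $B_{r_j/5}(z_j)\setminus S$. We obtain a map
\[
v_j:Z\to V_j:=\Omega\cap\{r_j/2<\dist(y_j,\cdot)<2r_j\}\,.
\]
Let $\bar g_j$ be $g_j$ followed by the radial projection to $Z$. The balls $B_{1/4}(a)$ are contractible and miss $o$, so $\bar g_jv_j$ has degree one. Apply Theorem \ref{thm:3mfd}(a) to the subgroup of classes on which $\bar g_j$ has degree zero. This gives an embedded sphere $\Sigma_j\subset V_j$ on which $\bar g_j$ has nonzero degree.

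The ball $B_{r_j/2}(y_j)$ lies in one component of $Y\setminus\Sigma_j$. So does $Y\setminus B_{3r_j}(y_j)$. Indeed, its points can be joined radially to points at distance $3r_j$ from $y_j$. These in turn can be joined to each other outside $\bar B_{2r_j}(y_j)$, because $Z$ is connected.

Suppose that these two components coincide. Then $\bar g_j$ is defined on the closure of the other component $U$. The set $S\cap U$ is compact and totally disconnected, so we can perturb $\bar g_j$ inside $U$ to be locally constant near it. After a further perturbation, the preimage of a generic point is a compact oriented $1$-manifold in $\bar U\setminus S$, with boundary in $\Sigma_j$. So the degree on $\Sigma_j$ is zero, a contradiction. $\qed$

\medskip
Thus all points of $S$ near $y$ have arbitrarily small neighborhoods bounded by spheres in $\Omega$. Let $U$ be a small such neighborhood of $y$. The manifold $\bar U\setminus S$ is connected, because $\Omega$ is.

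\claim{2.4} $\bar U$ is homeomorphic to a closed $3$-ball.

\smallskip
Let $K\subset\bar U\setminus S$ be compact and connected, with $\partial U\subset K$. Cover $S\cap U$ by finitely many neighborhoods $U_a$ as above, with closures in $U\setminus K$. Put their boundaries in general position and perform surgery along innermost discs. This yields disjoint spheres in $V=U\setminus(S\cup K)$, such that each $\partial U_a$ is homologous mod $2$ in $V$ to a sum of them. A path from $K$ to $S\cap U_a$ has odd intersection number with $\partial U_a$, so it meets one of the new spheres. Hence $K$ lies in a compact connected submanifold of $\bar U\setminus S$ bounded by spheres.

We obtain an exhaustion $K_1\subset K_2\subset\cdots$ of $\bar U\setminus S$ by such submanifolds, each contained in the relative interior of the next. By Lemma \ref{lem:torsion}, $K_1$ and the closures of the components of $K_{m+1}\setminus K_m$ are punctured $3$-spheres. So we can embed the $K_m$ compatibly in the closed unit ball, with $\partial U$ as its boundary, so that the complement of $K_m$ consists of balls of diameter less than $1/m$.

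The diameters of the components of $\bar U\setminus K_m$ also tend to zero. Otherwise a Hausdorff limit of such components would be a nondegenerate continuum in $S$. Therefore the embedding extends to a continuous bijection from $\bar U$ to the closed ball. $\qed$

\medskip
Claim 2.4 contradicts $y\in S$.

\subsection{Step 3}

We are left with the case where $S$ contains nondegenerate continua $K_j$ converging to $y$. For $z\in S$, call $(z,r)$ \emph{crossed} if some continuum in $S\cap B_{10r}(z)$ contains points $a,b$ with
\[
\dist(a,z)\ge r\,,\qquad\dist(b,z)\ge r\,,\qquad\dist(a,b)\ge\dist(a,z)+\dist(z,b)-r\,.
\]
Along a crossed admissible sequence, the limit cone is $C_\beta$. The continua converge to an interval of $A$, with $a$ and $b$ on opposite sides of $o$. In particular, $S_\infty\supset A\cap\bar B_1(o)$.

Let $3r_j=\diam K_j$, and choose $y_j\in K_j$ equidistant from two points that realize the diameter. Limits of $K_j$ at scale $r_j$ are intervals of length $3$ centered at $o$. So $(y_j,r_j)$ is crossed for large $j$. We fix this sequence for the rest of the step.

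\claim{3.1} If $z_j\in S\cap B_{r_j/2}(y_j)$ and $s_j=o(r_j)$, then $(s_j^{-1}Y,z_j,S)\to(C_\beta,o,A)$.

\smallskip
We show first that the following holds for $z\in S$ near $y$ and small $r$. If $(z,r)$ is crossed, then so is $(z',r')$, for all $z'\in S\cap B_{r/2}(z)$ and $r'\in[r/100,r/10]$.

It suffices to check this along an admissible sequence. Let $\hat t$ be the continuous approximation of the axial coordinate at scale $r$, in the original units. The crossing continuum meets both level sets $\hat t=\hat t(z')\pm2r'$. So it has a subcontinuum that joins them and stays between them. Since $S$ converges into the axis, this subcontinuum shows that $(z',r')$ is crossed.

By iteration, for large $j$ the pair $(z_j,s)$ is crossed for every $s\le r_j/10$. Taking $s=\Lambda s_j$ with $\Lambda$ arbitrary proves the claim. $\qed$

\medskip
We now open up the cone angle. On $C_\beta$, let $e$ be the distance of the Euclidean metric $dt^2+d\rho^2+\rho^2d\omega^2$. Then $\dist\le e\le\dist/\beta$. By the law of cosines, $e(a,b)$ is a continuous $1$-homogeneous function of the quadruple
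\[
\big(\dist(a,b),\ \rho(a),\ \rho(b),\ |t(a)-t(b)|\big)\,.
\]
Extend it to a continuous $1$-homogeneous function $E$ on $[0,\infty)^4$. We take $E$ symmetric in the two middle variables, with $u_1\le E(u)\le u_1/\beta$. On $Y$, let $\rho=\dist(\cdot,S)$, choose a nearest point $\xi(a)\in S$ for each $a$, and put
\[
e(a,b)=E\big(\dist(a,b),\rho(a),\rho(b),\dist(\xi(a),\xi(b))\big)\,.
\]
This function carries no useful information at scales far below $\rho$, so there we return slowly to $\dist$. Given a small $\eps>0$, choose $\chi:[0,\infty]\to[0,1]$ vanishing near $0$, equal to $1$ on $[\eps^2,\infty]$, and satisfying $|\chi(u)-\chi(u')|\le\eps|\log(u/u')|$. On both $C_\beta$ and $Y$, define for $a\ne b$
\[
q(a,b)^2=(1-\lambda)\dist(a,b)^2+\lambda\,e(a,b)^2\,,\qquad
\lambda=\chi\Big(\frac{\dist(a,b)}{\max\{\rho(a),\rho(b)\}}\Big)\,,
\]
and put $q(a,a)=0$. Then $\dist\le q\le\dist/\beta$, and $q$ is a continuous $1$-homogeneous function of the same quadruple.

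\claim{3.2} On $C_\beta$, the function $q$ is $\delta_\eps$-flat at every $(w,r)$, where $\delta_\eps\to0$ as $\eps\to0$.

\smallskip
Let $a,b\in B_r(w)$. Suppose first that $r\ge\eps\rho(w)$. Then $q(a,b)=e(a,b)$ unless $\dist(a,b)\le\eps^2(\rho(w)+r)\le2\eps r$. So $|q-e|\le2\eps r/\beta$, and the Euclidean coordinates give the required map.

Suppose now that $r<\eps\rho(w)$. In the coordinates $(t,\rho,\rho(w)\omega)$, the distances $\dist$ and $e$ agree with two fixed Euclidean norms $|\cdot|_1$ and $|\cdot|_2$, up to a factor $1+O(\eps)$. If $\dist(a,b)\ge\eps r$, then $\lambda$ differs from $\lambda_0=\chi(r/\rho(w))$ by $O(\eps|\log\eps|)$. Hence, for all pairs, $q$ is within $O(\eps|\log\eps|)\,r$ of the Euclidean norm $\big((1-\lambda_0)|\cdot|_1^2+\lambda_0|\cdot|_2^2\big)^{1/2}$. $\qed$

\medskip
Fix $\eps$ so small that $10\delta_\eps\le\delta(3)$, the constant of Proposition \ref{prop:reif}.

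\claim{3.3} For large $j$, the function $q$ on $Y$ is $\delta(3)$-flat at every $(w,s)$ with $w\in B_{r_j/j}(y_j)$ and $s\le r_j/j$.

\smallskip
Suppose that this fails at $(w_j,s_j)$ along a subsequence. If $\rho(w_j)=O(s_j)$, apply Claim 3.1 to $(\xi(w_j),s_j)$. Nearest points on $A$ are unique, so $q/s_j$ converges to the function $q$ of $C_\beta$, uniformly on bounded sets. This contradicts Claim 3.2.

So we may assume that $s_j/\rho(w_j)\to0$. Then $q=\dist$ on $B_{s_j}(w_j)$ for large $j$, since $\chi$ vanishes near $0$. By Claim 3.1, at scale $\rho(w_j)$ the points $w_j$ converge to a point of $C_\beta$ off the axis. Moreover $(w_j,\rho(w_j))$ is straight, because $(\xi(w_j),\rho(w_j))$ is admissible.

Choose $R_j\ge s_j$ with $R_j/\rho(w_j)\to0$ slowly. Then $(w_j,R_j)$ is straight, and the corresponding blow-up of $\tX$ is $\R^n$. By Corollary \ref{cor:regular}, $(s_j^{-1}Y,w_j)\to\R^3$, again a contradiction. $\qed$

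\medskip
By Proposition \ref{prop:reif}, $y_j$ is a manifold point for large $j$. This contradicts $y_j\in S$. Hence $S=\emptyset$.

\subsection{Step 4}

\begin{proof}[Proof of Theorem \ref{thm:three}]
We have shown that $Y$ is a manifold when $k=3$. If $k<3$, replace $M_i$ by its product with a fixed flat $T^{3-k}$. This replaces $Y$ by $Y\times\R^{3-k}$, which is therefore a $3$-manifold. A factor of a manifold is a homology manifold, and homology manifolds of dimension at most two are manifolds \cite[Section V.16]{Bredon}. So $Y$ is a $k$-manifold. It is contractible by Theorem \ref{thm:structure}(v).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
The groups $\Gamma_i$ are nilpotent, and abelian in the case of tori. Let $Q$ be the image of $G/H$ in the isometry group of $Y$. By Theorem \ref{thm:groups}(b), it is a finitely generated nilpotent group, and it is abelian in the case of tori.

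Suppose that $g\in Q$ has prime order. The torsion subgroup of $Q$ is finite and normal, so $g$ commutes with a torsion-free subgroup $Q'$ of finite index. By Theorem \ref{thm:three}, $Y/Q'$ is a closed aspherical manifold. By Smith theory, $g$ fixes a point of $Y$. It therefore acts on $Y/Q'$ with a fixed point, and trivially on $\pi_1(Y/Q')=Q'$. However, a finite group acting effectively on a closed aspherical manifold with a fixed point acts faithfully on its fundamental group \cite{CR}. So $g$ acts trivially on $Y/Q'$, and $g\in Q'$, a contradiction.

Thus $Q$ is torsion-free and acts freely. So $X=Y/Q$ is a closed aspherical $k$-manifold with fundamental group $Q$. By the classification of surfaces and the geometrization theorem \cite{Perelman}, $X$ is homeomorphic to a nilmanifold, and to $T^k$ when $Q$ is abelian.
\end{proof}

\end{document}
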